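\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand\R{\mathbb R}
\newcommand\one{\mathbf 1}
\newcommand\cD{\mathcal D}
\newcommand\cO{\mathcal O}
\DeclareMathOperator\adj{adj}
\DeclareMathOperator\diag{diag}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\title[Rigidly convex sets that cannot be tied along any plane]{Rigidly convex sets that cannot be tied to a spectrahedron along any plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a rigidly convex set in $\R^n$. Schweighofer proved, assuming an amalgamation conjecture, that for any finitely many planes through the origin some spectrahedron contains $C$ and agrees with $C$ on these planes. We show that this conclusion can fail for every single plane.

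For each $n\ge4$, we construct a compact rigidly convex set $C\subseteq\R^n$ with the following property. If $S\supseteq C$ is a spectrahedron and $\Pi$ is an affine plane meeting the interior of $C$, then only finitely many points of $C\cap\Pi$ lie on the boundary of $S$. The set $C$ is defined by an irreducible polynomial and has only finitely many singular boundary points.

In particular, the generalized Lax conjecture fails already for hyperbolic polynomials in five variables. For this we also give an explicit example of degree $16$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Helton and Vinnikov \cite{hv} proved that the rigidly convex subsets of $\R^2$ are spectrahedra. The generalized Lax conjecture (GLC) predicted the same in every dimension or, in homogeneous terms, that all hyperbolicity cones are spectrahedral. It holds for strictly hyperbolic polynomials \cite{kn} and for cubics in five variables \cite{net}, but it is false in general. OpenAI \cite{oa1} found a counterexample in $23$ variables, and afterwards a hyperbolicity cone that is not even the projection of a spectrahedron \cite{oa2}.

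One can still hope for good spectrahedral relaxations. Schweighofer \cite{schw} constructed a natural spectrahedron containing a given rigidly convex set $C$, see also \cite{ss2}. His main theorem \cite[Theorems 8.14 and 8.16]{schw} says that $C$ can be ``wrapped'' into a spectrahedron that is ``tied'' to it along any finitely many planes through the origin. This means that the spectrahedron contains $C$ and agrees with $C$ on these planes. The theorem assumes the weak real zero amalgamation conjecture \cite[Conjecture 7.6]{ss1}, which has since been disproved by Kummer and Sawall \cite{ks}. Their result does not decide whether the conclusion is true. Neither does the failure of GLC, because every planar section of $C$ through the origin is a spectrahedron.

Our main result is Theorem \ref{main}: \emph{In each dimension $n\ge4$ there is a compact rigidly convex set that cannot be tied to a spectrahedron along any affine plane meeting its interior. Within such a plane, a surrounding spectrahedron touches the set in finitely many points only.} Finitely many points of contact can always be achieved, even by a polyhedron. So the failure could not be more complete.

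The method also lowers the number of variables in the counterexample to GLC from $23$ to $5$. Theorem \ref{five} gives an explicit example with a short proof. By the Helton--Vinnikov theorem, there is nothing of this kind for $n\le2$. We do not treat the one remaining dimension $n=3$. We also make no attempt to keep the degree in Theorem \ref{main} small.

The basic idea is as follows. We give five variables the weights $0,2,3,4,6$ and consider cones that are invariant under the corresponding scaling. Any linear matrix inequality that holds on such a cone, whatever its size, degenerates under the scaling to inequalities of size four with the pattern of a Hankel matrix (Section \ref{sec:limit}). These are small enough to be excluded by hand. We then find a cone for which the obstruction appears along a real curve branch that passes through a fixed subspace of codimension two (Section \ref{sec:tangent}). A general plane meets this subspace and contains such a branch. The branch is far from the boundary of the cone. In Section \ref{sec:wrap}, we therefore combine many copies of the cone in such a way that every plane section is an irreducible curve and contains one of the branches. Contact at infinitely many points then propagates to that branch.

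Two ideas come from \cite{oa1}. One is to produce hyperbolic polynomials from matrices $Z-\Phi(X^{-1})$, where $\Phi$ is a positive map built from the Choi--Lam form \cite{cl}. The other is to rescale a hypothetical pencil along automorphisms of the cone. In \cite{oa1}, the matrices $X$ and $Z$ and the parameters of $\Phi$ are independent variables, and the contradiction comes from varying them separately. Here they all share the same five variables, and the obstruction is a different one. We read the Choi--Lam form as an indefinite quadratic form that is nonnegative on a cubic hypersurface, which is the point of view of \cite{bsv}. The relation between kernel vectors of a pencil and gradients, used in the last proof, is standard and appears for example in \cite{kn}.

\subsection{Hyperbolic polynomials and rigidly convex sets}
A real form $h$ on a real vector space $V$ is \emph{hyperbolic} in direction $e\in V$ if $h(e)\ne0$ and $\zeta\mapsto h(x+\zeta e)$ has only real roots for each $x\in V$. Its \emph{open cone} consists of those $x$ for which all these roots are negative. This set is convex, and it is the connected component of $e$ in $\{h\ne0\}$ \cite{gar,ren}. Its closure $K$ is the \emph{hyperbolicity cone}.

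If $V=\R e\oplus V_0$, then $p(w):=h(e+w)$ is a \emph{real zero polynomial} on $V_0$, and its \emph{rigidly convex set} is $C(p)=\{w\in V_0\mid e+w\in K\}$ \cite[Section 6]{schw}. We write $D_xh$ for the derivative of $h$ in direction $x$.

\subsection{Pencils and spectrahedra}
By a \emph{pencil} we mean a linear map $L$ from $V$ to the real symmetric matrices of some size. We write $\succeq0$ and $\succ0$ for positive semidefiniteness and definiteness. A cone is \emph{spectrahedral} if it has the form $\{x\mid L(x)\succeq0\}$. A \emph{spectrahedron} is defined in the same way with an affine map. At a prescribed interior point of such a set, the defining matrix can be assumed to be the identity \cite[Lemma 8.3]{schw}. The vector of all ones is denoted by $\one$.

\subsection{Semialgebraic sets}
We use semialgebraic choice, the expansion of semialgebraic functions of a small $t>0$ into convergent Puiseux series, and the usual rules for the dimensions of fibers and projections of semialgebraic sets \cite{bcr}. All limits in $t$ are taken for $t\to0$ from above.

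\subsection{Coordinates and weights}
We fix $n\ge4$ and write the elements of $V:=\R^{n+1}$ as
\[x=(x_0,x_2,x_3,x_4,x_6,y)\qquad\text{with }y\in\R^{n-4}.\]
When only five coordinates are given, we mean that $y=0$. We set $x_1:=x_5:=0$. The unit vector and the partial derivative belonging to $x_j$ are $E_j$ and $\partial_j$. Hyperbolicity always refers to the direction
\[e:=(3,1,0,1,2).\]
For $t>0$, we define the scaling
\[g_tx:=(x_0,\,t^{-2}x_2,\,t^{-3}x_3,\,t^{-4}x_4,\,t^{-6}x_6,\,t^{-9/2}y).\]
The variables $y$ serve only to reach dimensions above four and can be ignored on a first reading.

\section{Two hyperbolic polynomials in five variables}

\subsection{Definition}

For $A,B\in\R^3$, set
\[\chi(A,B):=A_1^2+A_2^2+A_3^2-2(A_1A_2+A_1A_3+A_2A_3)+B_1^2+B_2^2+B_3^2.\]
The next lemma restates the nonnegativity of the Choi--Lam form \cite{cl}.

\begin{lem}\label{choi}
If $A_1A_2A_3=B_1B_2B_3$, then $\chi(A,B)\ge0$.
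\end{lem}

\begin{proof}
Set $a_i:=|A_i|^{2/3}$. The inequality of arithmetic and geometric means gives $\sum_iB_i^2\ge3a_1a_2a_3$. By Schur's inequality,
\[\sum_ia_i^3+3a_1a_2a_3\ge\sum_{i<j}a_ia_j(a_i+a_j)\ge2\sum_{i<j}(a_ia_j)^{3/2}=2\sum_{i<j}|A_iA_j|.\qedhere\]
\end{proof}

\begin{df}\label{dfh}
For $x\in V$ and vectors $u,v$, consider the triples
\[\alpha:=(x_3u_0v_3,\ x_2u_1v_1,\ x_4u_2v_2),\qquad\beta:=(x_3u_2v_1,\ -x_2u_0v_2,\ -x_4u_1v_3).\]
We define a pencil $Z$ and a polynomial $F(u,v,x)$ in two ways.

In \emph{Case I}, rows and columns are indexed by $0,1,2,3$, and
\[Z(x):=(x_{i+j})_{i,j}=\begin{pmatrix}x_0&0&x_2&x_3\\0&x_2&x_3&x_4\\x_2&x_3&x_4&0\\x_3&x_4&0&x_6\end{pmatrix},\qquad F:=\chi(\beta,\alpha).\]

In \emph{Case II}, rows and columns are indexed by $0,0',1,2,3$, and
\[Z(x):=\begin{pmatrix}x_0&0&0&x_2&0\\0&x_0&0&x_2&x_3\\0&0&x_2&x_3&-x_4\\x_2&x_2&x_3&x_4&0\\0&x_3&-x_4&0&x_6\end{pmatrix},\qquad F:=\chi(\alpha,\beta).\]

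In both cases, $u$ and $v$ are indexed like the rows of $Z$. Since $F$ is a quadratic form in each of $u$ and $v$, there is a unique linear map $\Phi_x$ on symmetric matrices with $v^T\Phi_x(uu^T)v=F(u,v,x)$. For $\eta>0$, set
\[\Sigma(x):=Z(x)-\eta^2\,\Phi_x(Z(x)^{-1})\qquad\text{and}\qquad h:=(\det Z)^3\det\Sigma.\]
We have $Z(e)\succ0$, and we always take $\eta$ so small that $\Sigma(e)\succ0$.
\end{df}

The map $\Phi_x$ depends only on $(x_2,x_3,x_4)$, and it is homogeneous of degree two in these variables. Its values vanish outside the rows and columns $1,2,3$. Hence $h$ is a form, of degree $16$ in Case I and of degree $20$ in Case II. The entries of $\alpha$ and of $\beta$ have the same product. By Lemma \ref{choi}, $\Phi_x$ therefore maps positive semidefinite matrices to positive semidefinite matrices.

\begin{ex}
In Case I, the nonzero block of $\Phi_x(U)$ is
\[\begin{pmatrix}x_2^2U_{11}+x_3^2U_{22}&x_2x_3U_{02}&x_3x_4U_{12}\\x_2x_3U_{02}&x_2^2U_{00}+x_4^2U_{22}&-x_2x_4U_{01}\\x_3x_4U_{12}&-x_2x_4U_{01}&x_3^2U_{00}+x_4^2U_{11}\end{pmatrix}.\]
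\end{ex}

\subsection{The hyperbolicity cones}

\begin{pro}\label{hyp}
In both cases, $h$ is hyperbolic with open cone
\[\Omega:=\{x\in V\mid Z(x)\succ0,\ \Sigma(x)\succ0\}.\]
Moreover, $h(g_tx)=t^{-48}h(x)$ and $g_t\Omega=\Omega$ for all $t>0$.
\end{pro}

\begin{proof}
Fix $x\in V$. Diagonalizing $Z(x)$ and $Z(e)$ simultaneously, we find real numbers $\zeta_k$ and real vectors $u_k$ such that
\[Z(x+\zeta e)^{-1}=\sum_k\frac{u_ku_k^T}{\zeta-\zeta_k}\qquad\text{and}\qquad\sum_ku_ku_k^T=Z(e)^{-1}.\]
Dividing the quadratic polynomial $\zeta\mapsto\Phi_{x+\zeta e}(u_ku_k^T)$ by $\zeta-\zeta_k$ with remainder, we get
\begin{equation}\label{pick}
\Sigma(x+\zeta e)=\zeta\,\Sigma(e)+M-\sum_k\frac{M_k}{\zeta-\zeta_k},
\end{equation}
where $M$ is real symmetric and $M_k=\eta^2\Phi_{x+\zeta_ke}(u_ku_k^T)\succeq0$. For nonreal $\zeta$, this matrix has definite imaginary part and is thus invertible. So is $Z(x+\zeta e)$. Hence $h$ is hyperbolic.

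If $x\in\Omega$, then all $\zeta_k$ are negative and \eqref{pick} is increasing for $\zeta\ge0$. So $\Omega$ is contained in the open cone of $h$. On $\Omega$ we have $0\prec\Sigma\preceq Z$, and thus $0<h\le(\det Z)^4$. At a boundary point of $\Omega$, either $Z$ is singular, or $Z$ is invertible and $\Sigma$ is singular. In both situations $h$ vanishes there. Since the open cone is connected, it equals $\Omega$.

Finally, let $T$ be the diagonal matrix with entry $t^{-i}$ in row $i$, where $0'$ counts as $0$. Then $Z(g_tx)=TZ(x)T$ and $F(T^{-1}u,T^{-1}v,g_tx)=F(u,v,x)$. Hence $\Sigma(g_tx)=T\Sigma(x)T$, which gives the last statement.
\end{proof}

The next lemma describes $\Sigma$ close to the hypersurface $\det Z=0$. Keep in mind that $\Sigma$, $h$ and $\Omega$ depend on $\eta$.

\begin{lem}\label{expand}
Suppose that $Z(x)$ has the one-dimensional kernel $\R v$. Let $c$ be a multiple of $E_0$ or of $E_6$ with $v^TZ(c)v=1$, and let $\theta>0$.
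\begin{enumerate}[(a)]
\item For $\eta\to0$, we have
\[\Sigma(x+\eta\theta c)=Z(x)+\eta M+O(\eta^2)\qquad\text{with}\qquad v^TMv=\theta-\frac{F(v,v,x)}\theta.\]
The left hand side extends analytically to $\eta=0$, jointly in $\theta$ and in any parameters on which $x$ and $v$ depend analytically.
\item Let moreover $Z(x)\succeq0$. If $\theta^2>F(v,v,x)$, then $x+\eta\theta c\in\Omega$ for small $\eta$. If $\theta^2<F(v,v,x)$, then $x+\eta\theta c\notin\overline\Omega$ for small $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\adj Z(x)=\mu vv^T$ with $\mu\ne0$, and so $\det Z(x+\delta c)=\mu\delta+O(\delta^2)$. Hence $\delta Z(x+\delta c)^{-1}$ is analytic at $\delta=0$ with value $vv^T$. Since $\Phi_{x+\delta c}=\Phi_x$, substituting $\delta=\eta\theta$ gives (a) with $M=\theta Z(c)-\theta^{-1}\Phi_x(vv^T)$.

In (b), we have $Z(x+\eta\theta c)\succ0$. For small $\eta$, the smallest eigenvalue of $\Sigma(x+\eta\theta c)$ has the sign of $v^TMv$.
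\end{proof}

\section{Scaling limits of linear matrix inequalities}\label{sec:limit}

\subsection{Reduction to size four}

\begin{df}
A \emph{weighted Hankel pencil} is a pencil of the form
\[G(x)=(\kappa_{ij}x_{i+j})_{0\le i,j\le3}\]
with real numbers $\kappa_{ij}=\kappa_{ji}$. Its \emph{associated linear form} is $\lambda_G(x):=\one^TG(x)\one$.
\end{df}

\begin{lem}\label{limit}
Let $\Omega$ be the cone from either case. Let $L$ be a pencil with $L(e)\succ0$ such that, for each $x\in\Omega$, we have $L(g_tx)\succeq0$ for all small $t>0$. Let $v(t)\ne0$ be a vector of convergent real Puiseux series. After multiplying $v(t)$ by a suitable rational power of $t$, there is a weighted Hankel pencil $G$ with the following properties.
\begin{enumerate}[(a)]
\item $G(x)\succeq0$ for all $x\in\Omega$.
\item $v(t)^TL(g_tx)v(t)\to\lambda_G(x)$ for all $x\in V$, and $\lambda_G(e)>0$.
\item If $a(t)\to a$ in $V$ and $L(g_ta(t))v(t)=0$ for small $t>0$, then $G(a)\one=0$.
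\end{enumerate}
\end{lem}

\begin{proof}
Write $v(t)=\sum_rv_rt^r$ and $L(g_tx)=\sum_jt^{-j}L_j(x)$. Here $L_j$ involves only the variables of weight $j$, and $L_j=0$ unless $j\in\{0,2,3,4,\frac92,6\}$. Consider the triples $(r,s,j)$ for which the linear form $v_r^TL_j(\cdot)v_s$ is nonzero. There are such triples because $L(e)\succ0$. The numbers $r+s-j$ are bounded below and have bounded denominators, so there is a least one. We multiply $v(t)$ by a power of $t$ so that it becomes $0$. Then the limits
\[G_{rs}(x):=\lim t^{r+s}v_r^TL(g_tx)v_s=v_r^TL_{r+s}(x)v_s\]
exist. Only finitely many of these linear forms are nonzero, and at least one is. For $x\in\Omega$, the matrix $G(x):=(G_{rs}(x))_{r,s}$ is positive semidefinite, since each finite principal submatrix is a limit of such matrices.

The set $\Omega$ is invariant under all translations of $y$. Hence $G$ does not depend on $y$. The coordinate $x_3$ changes its sign near $e$, so it cannot occur on the diagonal. Thus $G_{rr}=0$ unless $r\in\{0,1,2,3\}$. All other rows of $G$ vanish on the open set $\Omega$, and hence identically. After deleting them, $G$ is a weighted Hankel pencil satisfying (a).

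By our normalization, no negative power of $t$ occurs in $v(t)^TL(g_tx)v(t)$ or in $t^rv_r^TL(g_tx)v(t)$. These linear forms in $x$ therefore converge to $\lambda_G(x)$ and to $\sum_sG_{rs}(x)$, respectively. This proves (c) and the first part of (b).

Choose $x\in\Omega$ with $G(x)\ne0$. The vectors $w_\tau:=(1,\tau^{-1},\tau^{-2},\tau^{-3})$ with $\tau>0$ span $\R^4$. So $\lambda_G(g_\tau x)=w_\tau^TG(x)w_\tau>0$ for some $\tau$. Being nonzero and nonnegative on the open set $\Omega$, the linear form $\lambda_G$ is positive at $e$.
\end{proof}

\subsection{The generalized Lax conjecture in five variables}

The following theorem is not needed later, but it shows the mechanism in its simplest form.

\begin{thm}\label{five}
Let $n=4$, and let $h$ be the hyperbolic form of degree $16$ in five variables from Case I. For all sufficiently small $\eta>0$, its hyperbolicity cone $\overline\Omega$ is not spectrahedral.
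\end{thm}

\begin{proof}
For $0<\varrho<1$, set $q:=\varrho^2(1-\varrho)$ and
\[x_\varrho:=\left(1-\varrho+\tfrac1\varrho,\ 1,\ 1-\varrho,\ 1,\ 1-\varrho+\tfrac1\varrho\right),\quad v_\varrho:=(\varrho,1,-1,-\varrho),\quad c_\varrho:=\varrho^{-2}E_6.\]
Then
\begin{equation}\label{laplace}
\diag(v_\varrho)\,Z(x_\varrho+\delta c_\varrho)\diag(v_\varrho)=
\begin{pmatrix}\varrho+q&0&-\varrho&-q\\0&1&\varrho-1&-\varrho\\-\varrho&\varrho-1&1&0\\-q&-\varrho&0&\varrho+q+\delta\end{pmatrix}.
\end{equation}
For $\delta=0$, this is the Laplacian of a $4$-cycle with positive edge weights. So $Z(x_\varrho)\succeq0$ with kernel $\R v_\varrho$. Also $v_\varrho^TZ(c_\varrho)v_\varrho=1$.

At $(v_\varrho,v_\varrho,x_\varrho)$, we have $\alpha=(-q,1,1)$ and $\beta=(\varrho-1,\varrho,\varrho)$. Therefore
\[F(v_\varrho,v_\varrho,x_\varrho)=3+2\varrho-3\varrho^2+q^2.\]
For $\varrho=\frac16,\frac13,\frac12$, we get $q=\frac5{216},\frac{16}{216},\frac{27}{216}$. The value of $F$ exceeds $\frac{10}3$ for $\varrho=\frac13$, and it is at most $\frac{13}4+\frac1{64}<\frac{33}{10}$ for the other two. Set $\theta:=\sqrt{33/10}$ and $z_\varrho:=x_\varrho+\eta\theta c_\varrho$. For small $\eta$, Lemma \ref{expand}(b) yields
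\[z_{1/6},\,z_{1/2}\in\Omega\qquad\text{and}\qquad z_{1/3}\notin\overline\Omega.\]

The matrix \eqref{laplace} for $\varrho=\frac13$ is the average of those for $\varrho=\frac16$ and $\varrho=\frac12$. With $w_\varrho:=(3\varrho,1,1,3\varrho)$, it follows entry by entry that
\begin{equation}\label{average}
\lambda_G(z_{1/3})=\tfrac12\,w_{1/6}^TG(z_{1/6})w_{1/6}+\tfrac12\,w_{1/2}^TG(z_{1/2})w_{1/2}
\end{equation}
for every weighted Hankel pencil $G$.

Now assume that $\overline\Omega=\{x\mid L(x)\succeq0\}$, where we may take $L(e)\succ0$. Choose $\varepsilon>0$ with $z:=z_{1/3}+\varepsilon e\notin\overline\Omega$. Then $g_tz\notin\overline\Omega$ for all $t>0$. So there is a semialgebraic $v(t)$ with $v(t)^TL(g_tz)v(t)<0$. Lemma \ref{limit} provides $G$ with $G\succeq0$ on $\Omega$, $\lambda_G(z)\le0$ and $\lambda_G(e)>0$. Thus $\lambda_G(z_{1/3})<0$, contradicting \eqref{average}.
\end{proof}

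\section{An obstruction that is seen by general planes}\label{sec:tangent}

From now on we work in Case II.

\subsection{A tangent hyperplane that no weighted Hankel pencil produces}

\begin{pro}\label{bad}
For all sufficiently small $\eta>0$, there is a point $a=(a_0,1,-1,0,0)$ with $a_0\ne0$, $h(a)=0$ and $\partial_0h(a)\ne0$ such that no weighted Hankel pencil $G$ has all three of the following properties.
\begin{enumerate}[(i)]
\item $G\succeq0$ on $\Omega$.
\item $G(a)\one=0$.
\item $\lambda_G$ is a nonzero multiple of $x\mapsto D_xh(a)$.
\end{enumerate}
\end{pro}

\begin{proof}
\textbf{Claim 1.} For small $\eta$, there is a point $a=(a_0,1,-1,0,0)$ with $a_0\ne0$, $h(a)=0$ and $\partial_0h(a)\ne0$ such that the numbers $\ell_j:=\partial_jh(a)/\partial_0h(a)$ satisfy
\[\ell_6=1+O(\eta)\qquad\text{and}\qquad\ell_4+\ell_6=-\frac5{\sqrt6}\,\eta+O(\eta^2).\]

\smallskip\noindent
\textbf{Justification.} Set
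\[x(s):=(-1,1,-1,s,s+s^2)\qquad\text{and}\qquad v(s):=(1,0,1+s,1,1).\]
One checks that $Z(x(s))v(s)=0$ and $v(s)^TZ(E_0)v(s)=1$, and that $v(0)$ spans the kernel of $Z(x(0))$. In particular, $\partial_0\det Z\ne0$ at $x(0)$.

Write $x':=(x_2,x_3,x_4,x_6)$ and $a':=(1,-1,0,0)$. Near $x(0)$, the hypersurface $\det Z=0$ is an analytic graph $x_0=\psi(x')$. On it there is an analytic kernel vector $v$ with $v^TZ(E_0)v=1$, which equals $v(s)$ at $x(s)$. Differentiating $Zv=0$ and multiplying by $v^T$ gives $\partial_6\psi=-v^TZ(E_6)v$. Moreover, $\psi$ is constant along $x(s)$. Hence
\[\partial_6\psi(a')=-1\qquad\text{and}\qquad(\partial_4+\partial_6)\psi(a')=0.\]
Let $\varphi(x')$ be the value of $F(v,v,x)$ on the graph. At $x(s)$, we have
\[\alpha=(-1,(1+s)^2,s),\qquad\beta=(-1-s,-1,-s-s^2),\]
and so $\chi(\alpha,\beta)=6+10s+O(s^2)$. Thus $\varphi(a')=6$ and $(\partial_4+\partial_6)\sqrt\varphi\,(a')=5/\sqrt6$.

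By Lemma \ref{expand}(a), the function $\eta^{-1}\det\Sigma(\psi(x')+\eta\theta,x')$ is analytic in $(x',\theta,\eta)$ near $(a',\sqrt6,0)$. For $\eta=0$, it equals $\theta-\varphi(x')/\theta$ times a nonvanishing function of $x'$. By the implicit function theorem, it has a simple zero $\theta(x',\eta)$ that is analytic and satisfies $\theta(x',0)=\sqrt{\varphi(x')}$.

For small $\eta>0$, consider the graph $x_0=\psi(x')+\eta\theta(x',\eta)$. On it, $\det Z\ne0$, $h=0$ and $\partial_0h\ne0$. Let $a$ be its point over $a'$. Then $a_0=-1+O(\eta)$ and $\ell_j=-\partial_j(\psi+\eta\theta)(a')$ for $j\in\{4,6\}$. This proves Claim 1.

\smallskip\noindent
\textbf{Claim 2.} For small $\eta$, there is $\xi_0\in\R$ such that $\xi:=(\xi_0,2,-1,1,1+2\eta)\in\Omega$.

\smallskip\noindent
\textbf{Justification.} Let $Z'$ be the block of $Z$ in the rows and columns $1,2,3$. If $Z'\succ0$ and $x_0\to\infty$, then $Z^{-1}\to0\oplus Z'^{-1}$. The upper left $2\times2$ block of $\Sigma$ is $x_0$ times the identity, and the off-diagonal block does not depend on $x_0$. So it suffices to show that $Z'$ and the lower right $3\times3$ block of $Z-\eta^2\Phi_x(0\oplus Z'^{-1})$ are positive definite at $x'=(2,-1,1,1+2\eta)$.

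At $x'=(2,-1,1,1)$, the matrix
\[Z'=\begin{pmatrix}2&-1&-1\\-1&1&0\\-1&0&1\end{pmatrix}\]
is positive semidefinite with kernel $\R\one$. For $u=v=(0,0,1,1,1)$, we get $\alpha=(0,2,1)$, $\beta=(-1,0,-1)$ and $F=3$. Since $2^2>3$, the proof of Lemma \ref{expand}, applied to $Z'$ with $c=E_6$ and $\theta=2$, gives Claim 2.

\smallskip
Now suppose that $G=(\kappa_{ij}x_{i+j})$ satisfies (i), (ii) and (iii). By (iii), $\lambda_G(x)=\kappa_{00}\sum_j\ell_jx_j$ with $\kappa_{00}\ne0$. By (i), $\kappa_{00}>0$. The row of (ii) with index $1$ reads $\kappa_{11}-\kappa_{12}=0$. For $w:=(0,1,1,1)$, we obtain
\begin{align*}
0\le w^TG(\xi)w&=2\kappa_{11}-2\kappa_{12}+(\kappa_{22}+2\kappa_{13})+(1+2\eta)\kappa_{33}\\
&=\kappa_{00}\bigl(\ell_4+(1+2\eta)\ell_6\bigr).
\end{align*}
By Claim 1, the last bracket equals $(2-5/\sqrt6)\eta+O(\eta^2)$. It does not depend on $G$, and it is negative for small $\eta$ because $24<25$. This is a contradiction.
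\end{proof}

We fix $\eta$ and $a$ as in Proposition \ref{bad} for the rest of the article.

\subsection{A barrier function}

\begin{df}
We set
\[f:=x_0^2\,\frac{D_eh}h+\frac{x_3^2}{x_2}+\frac{\|y\|^2}{x_4}\qquad\text{and}\qquad\Delta:=x_2x_4h.\]
\end{df}

The rational function $f$ is homogeneous of degree one, and $\Delta f$ is a polynomial. The form $\Delta$ is hyperbolic of degree $22$ and has no zero in $\Omega$. Put $e(t):=g_t^{-1}e$, which is polynomial in $t$ and tends to $3E_0$. Proposition \ref{hyp} gives
\begin{equation}\label{fscale}
f(g_tx)=x_0^2\,\frac{D_{e(t)}h(x)}{h(x)}+t^{-4}\frac{x_3^2}{x_2}+t^{-5}\frac{\|y\|^2}{x_4}.
\end{equation}

\begin{lem}\label{barrier}
\begin{enumerate}[(a)]
\item For each $x\in V$, there are real numbers $c$, $\zeta_k$ and $r_k\ge0$ such that $f(x+\zeta e)=f(e)\zeta+c+\sum_kr_k/(\zeta-\zeta_k)$.
\item On $\Omega$, the function $f$ is positive. It tends to $\infty$ at each boundary point of $\Omega$ outside the line $\R E_6$.
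\item For each $x\in\Omega$, we have $t^6g_tx\to x_6E_6$ and $f(t^6g_tx)\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\zeta_1,\dots,\zeta_{20}$ are the roots of $h(x+\zeta e)$, then $(D_eh/h)(x+\zeta e)=\sum_k1/(\zeta-\zeta_k)$. So $f(x+\zeta e)$ is a sum of fractions whose numerators are squares of real polynomials of degree at most one and whose denominators are real and monic of degree one. This gives (a), where the coefficient of $\zeta$ is determined by homogeneity.

The same formula shows that $D_eh/h$ is positive on $\Omega$ and tends to $\infty$ at its boundary. The coordinates $x_0$, $x_2$ and $x_4$ are positive on $\Omega$. For (b), it thus remains to consider a boundary point with $x_0=0$. There $Z\succeq0$ forces $x_2=0$ and then $x_3=x_4=0$. If the point is not on $\R E_6$, then $y\ne0$, and the last term of $f$ tends to $\infty$.

Part (c) follows from \eqref{fscale}.
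\end{proof}

\subsection{Finding the tangent hyperplane along a plane curve}

The next lemma shows that the tangent hyperplane at $a$ appears as a limit along a general plane section of the hypersurface $f=f_0$. This does not depend on the function $f_0$, as long as it is regular at one specific point.

\begin{lem}\label{branch}
Let $W\subseteq V$ be a three-dimensional subspace on which $x_0,x_2,x_3$ are coordinates, and let $b\in W$ be the point with coordinates $(0,0,-1)$. Suppose that $x_4(b)\ne0$, and let $f_0$ be a real rational function on $V$ that is regular at $b$. Then there is an analytic arc $u(t)$ in $W$ with $u(0)=b$, $x_2(u(t))=t$ and $x_3(u(t))=-1$ such that the following hold.
\begin{enumerate}[(a)]
\item $a(t):=t^{-3}g_t^{-1}u(t)$ converges to $a$.
\item For small $t>0$, we have $\Delta(u(t))\ne0$ and $f_0(u(t))=f(u(t))$.
\item There are real numbers $c(t)\ne0$ such that
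\[c(t)\,D_{g_tx}(f_0-f)(u(t))\to D_xh(a)\qquad\text{for all }x\in V.\]
\end{enumerate}
\end{lem}

\begin{proof}
The function $f_1:=f_0-\|y\|^2/x_4$ is regular at $b$. By \eqref{fscale},
\begin{align*}
\Theta_t(x)&:=-t\,h(x)\,(f_0-f)(t^3g_tx)\\
&\phantom{:}=\left(\frac{x_3^2}{x_2}-tf_1(t^3g_tx)\right)h(x)+t^4x_0^2\,D_{e(t)}h(x).
\end{align*}
Let $u=u(\sigma,t)\in W$ be the point with coordinates $(t^3\sigma,t,-1)$. Then
\[t^{-3}g_t^{-1}u=\bigl(\sigma,\ 1,\ -1,\ t\,x_4(u),\ t^3x_6(u),\ t^{3/2}y(u)\bigr).\]
Since $h$ does not involve $y$, the value of $\Theta_t$ at this point is analytic in $(\sigma,t)$ near $(a_0,0)$. For $t=0$, it equals $h(\sigma,1,-1,0,0)$, which has a simple zero at $\sigma=a_0$. The implicit function theorem yields an analytic zero $\sigma(t)$ with $\sigma(0)=a_0$. Set $u(t):=u(\sigma(t),t)$. Then (a) holds.

The equation $\Theta_t(a(t))=0$ gives
\[h(a(t))=-3a_0^2\,\partial_0h(a)\,t^4+O(t^5),\]
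which is nonzero for small $t>0$. This implies (b).

At $x=a(t)$, the large bracket in $\Theta_t$ tends to $1$. Its gradient there is $O(t^{-2})$, because the norm of $g_t$ is $O(t^{-6})$. As $h(a(t))=O(t^4)$, we conclude that $D_x\Theta_t(a(t))\to D_xh(a)$. On the other hand, (b) and the definition of $\Theta_t$ show that
\[D_x\Theta_t(a(t))=-t^4h(a(t))\,D_{g_tx}(f_0-f)(u(t)).\]
This proves (c).
\end{proof}

\section{Rigidly convex sets that cannot be tied}\label{sec:wrap}

\subsection{Combining many copies of the cone}

Set $V_0:=\{x\in V\mid x_0=0\}\cong\R^n$, so that each element of $V$ is uniquely of the form $se+w$ with $s\in\R$ and $w\in V_0$. The Grassmannian of three-dimensional subspaces of $V$ has dimension $3n-6$. We set $m:=4(3n-5)$ and fix an even number
\[d>3n-6+22m(22m+1).\]

\begin{df}\label{datum}
A \emph{datum} consists of linear maps $\pi_1,\dots,\pi_m\colon V\to V$ with $\pi_je=e$ and of real forms $Q$ and $R$ on $V$ of degrees $d$ and $d+1$. The data form a real affine space. If $Q\ne0$, we set
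\[\gamma:=\frac RQ-\sum_{j=1}^mf\circ\pi_j,\qquad\gamma_j:=\gamma+f\circ\pi_j,\qquad N:=Q\prod_{j=1}^m\Delta\circ\pi_j.\]
We call the datum \emph{admissible} if the following hold.
\begin{enumerate}[(i)]
\item All $\pi_j$ are invertible, $Q(e)>0$ and $\gamma(e)>0$.
\item For each unit vector $w\in V_0$, the roots of $s\mapsto Q(se+w)$ are real and simple, the largest one is positive, and $(R/Q)(se+w)$ has a negative residue at each of them. In particular, $Q$ is hyperbolic. We denote its open cone by $\Omega_Q$.
\item For each $j$, the point $c_j:=\pi_j^{-1}E_6$ lies in $\Omega_Q$ and in $\pi_i^{-1}\Omega$ for all $i\ne j$, and $\gamma_j(c_j)>0$.
\end{enumerate}
For an admissible datum, we let $P$ be the numerator of $\gamma$ in lowest terms and set
\[\cD:=\Omega_Q\cap\bigcap_{j=1}^m\pi_j^{-1}\Omega\qquad\text{and}\qquad\cO:=\{x\in\cD\mid\gamma(x)>0\}.\]
\end{df}

\begin{lem}\label{exist}
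The admissible data form a nonempty open semialgebraic set.
\end{lem}

\begin{proof}
The conditions are semialgebraic. They are open, for (ii) by compactness of the unit sphere.

Choose distinct unit vectors $w_1,\dots,w_m\in V_0$ and automorphisms $T_j$ of $V_0$ with $T_jw_j=E_6$. Define
\[\pi_j(se+w):=(s-w_j^Tw)\,e+\varepsilon T_jw.\]
For $\varepsilon>0$, this map is invertible, fixes $e$ and sends $e+w_j$ to $\varepsilon E_6$. For $i\ne j$, we have $1-w_j^Tw_i>0$. So $\pi_j(e+w_i)\in\Omega$ if $\varepsilon$ is small. Now take
\[Q:=\prod_{k=1}^{d/2}\bigl((k+1)^2s^2-\|w\|^2\bigr)\qquad\text{and}\qquad R:=\Lambda sQ-\|w\|^2D_eQ.\]
Then (ii) holds with all residues equal to $-1$, and $e+w_j\in\Omega_Q$. The remaining inequalities $\gamma(e)>0$ and $\gamma_j(c_j)>0$ hold for large $\Lambda$.
\end{proof}

\begin{pro}\label{cone}
For each admissible datum, the following hold.
\begin{enumerate}[(a)]
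\item $D_e\gamma(x)>0$ for all $x\in V$ with $N(x)\ne0$.
\item Each boundary point of $\cO$ outside the lines $\R c_1,\dots,\R c_m$ lies in $\cD$ and is a zero of $\gamma$.
\item $P$ is hyperbolic with open cone $\cO$.
\item For each $j$ and each $x\in\Omega$, we have $\pi_j^{-1}g_tx\in\cO$ for all small $t>0$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $x\in V$. By Definition \ref{datum}(ii) and Lemma \ref{barrier}(a),
\begin{equation}\label{gammapick}
\gamma(x+\zeta e)=\gamma(e)\zeta+c-\sum_k\frac{r_k}{\zeta-\zeta_k}
\end{equation}
with real numbers $c$, $\zeta_k$ and $r_k\ge0$. This proves (a).

(b) Let $x$ be a boundary point of $\cD$ outside the given lines. If $x\in\Omega_Q$, then $R/Q$ is continuous at $x$, and some $f\circ\pi_j$ tends to $\infty$ at $x$ by Lemma \ref{barrier}(b). Otherwise $x$ is a nonzero boundary point of $\Omega_Q$. Then $Q(x)=0$ and $R(x)<0$ by Definition \ref{datum}(ii), so that $R/Q$ tends to $-\infty$. All $f\circ\pi_j$ are positive on $\cD$. In both cases, $\gamma$ therefore tends to $-\infty$ as we approach $x$ from within $\cD$. Hence $x\notin\overline\cO$, and (b) follows.

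(c) The form $N$ is hyperbolic and is a multiple of the reduced denominator of $\gamma$. For nonreal $\zeta$, the right hand side of \eqref{gammapick} is nonreal. Together with $\gamma(e)>0$, this shows that $P$ is hyperbolic. Let $\Omega_P$ be its open cone.

For $x\in\cO$, the ray $x+\R_{\ge0}e$ stays in $\cD$, and by (a) it stays in $\cO$. Thus $\cO\subseteq\Omega_P$. If we remove the lines $\R c_j$ from $\Omega_P$, we are left with a connected set that contains $e$. By (b), it contains no boundary point of $\cO$, so it lies in $\cO$. In particular, $\Omega_P\subseteq\overline\cD$. Since $\cD$ is open and convex, we get $\Omega_P\subseteq\cD$. But $\cD$ does not meet the lines $\R c_j$. So nothing was removed, and $\Omega_P=\cO$.

(d) The points $t^6\pi_j^{-1}g_tx$ lie in $\pi_j^{-1}\Omega$ and converge to $x_6c_j$, where $x_6>0$. By Definition \ref{datum}(iii), they lie in $\cD$ for small $t$. By Lemma \ref{barrier}(c), the values of $\gamma$ at these points converge to $x_6\gamma_j(c_j)>0$.
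\end{proof}

\subsection{General position with respect to all planes}

\begin{pro}\label{general}
There is an admissible datum such that each three-dimensional subspace $W\subseteq V$ meeting $\cD$ has the following two properties.
\begin{enumerate}[(a)]
\item For some $j$, the forms $x_0,x_2,x_3$ are coordinates on $\pi_jW$, the point $b\in\pi_jW$ with coordinates $(0,0,-1)$ satisfies $x_4(b)\ne0$, and neither $Q$ nor any $\Delta\circ\pi_i$ with $i\ne j$ vanishes at $\pi_j^{-1}b$.
\item $\gamma|_W=Y/Y'$, where $Y$ is an irreducible real form on $W$ and $Y'$ divides $N|_W$.
\end{enumerate}
\end{pro}

\begin{proof}
Consider the pairs consisting of an admissible datum and a subspace $W$ that meets $\cD$ and violates (a) or (b). They form a semialgebraic set. We show that, for each fixed $W$, the data occurring in such a pair have codimension greater than $3n-6$. The union over all $W$ then has positive codimension, and the claim follows from Lemma \ref{exist}. So fix $W$.

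\smallskip
(a) For a linear map $\pi\colon V\to V$ with $\pi e=e$, let $b(\pi)\in W$ be the cross product of the linear forms $x_0\circ\pi|_W$ and $x_2\circ\pi|_W$ with respect to a fixed basis of $W$. It depends polynomially on $\pi$, and both forms vanish on it. We have $x_3(\pi b(\pi))\ne0$ if and only if $x_0\circ\pi$, $x_2\circ\pi$ and $x_3\circ\pi$ are coordinates on $W$. For a nonzero form $H$ on $W$, set
\[\Psi_H(\pi):=x_3(\pi b(\pi))\cdot x_4(\pi b(\pi))\cdot H(b(\pi)).\]

This polynomial in $\pi$ does not vanish identically. Indeed, choose a basis $b_0,b_1,b_2$ of $W$ with $H(b_0)\ne0$, and with $b_2=e$ in case $e\in W$. There is a linear map $\pi$ with $\pi b_0=E_3+E_4$, $\pi b_1=E_0$ and $\pi b_2=\pi e=e$. Then $b(\pi)$ is a nonzero multiple of $b_0$, and $\Psi_H(\pi)\ne0$.

If $W$ meets $\cD$, then the forms $H_0:=Q|_W$ and $H_i:=\Delta\circ\pi_i|_W$ for $1\le i\le m$ are nonzero. If moreover (a) fails, then there is a map $\iota\colon\{1,\dots,m\}\to\{0,\dots,m\}$ without fixed points such that
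\[\Psi_{H_{\iota(j)}}(\pi_j)=0\qquad\text{for all }j.\]
There are finitely many such maps, so we may fix $\iota$. For a uniformly random subset $I\subseteq\{1,\dots,m\}$, the set $\{j\in I\mid\iota(j)\notin I\}$ has expected size at least $m/4$. Hence there is a set $J$ of at least $3n-5$ indices with $\iota(J)\cap J=\emptyset$.

Now fix $Q$, $R$ and all $\pi_i$ with $i\notin J$. This determines $H_{\iota(j)}$ for all $j\in J$. Each $\pi_j$ with $j\in J$ must then satisfy its own nontrivial polynomial equation. The codimension is therefore at least $3n-5$.

\smallskip
(b) Fix $\pi_1,\dots,\pi_m$ such that $W$ meets $\bigcap_j\pi_j^{-1}\Omega$. The sum $\sum_jf\circ\pi_j$ is positive on this intersection. Write its restriction to $W$ in lowest terms as $A/B$. Then $B$ divides $\prod_j\Delta\circ\pi_j|_W$, $\deg B\le22m$ and $\deg A=\deg B+1$. On $W$, we have
\[\gamma=\frac Y{QB}\qquad\text{with}\qquad Y:=RB-QA.\]
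So (b) holds whenever $Y$ is irreducible.

Let $k:=d+1+\deg B$. The linear map $(Q,R)\mapsto Y$ has as its image the degree $k$ part of the ideal $(A,B)$. Since $A$ and $B$ are coprime ternary forms, this image has codimension at most $\deg A\deg B\le22m(22m+1)$ among all forms of degree $k$ on $W$. For $0<i<k$, the products of two forms of degrees $i$ and $k-i$ make up a set of dimension at most
\[\binom{i+2}2+\binom{k-i+2}2-1=\binom{k+2}2-i(k-i).\]
So the reducible forms have codimension at least $k-1\ge d$. The pairs $(Q,R)$ for which $Y$ is not irreducible thus have codimension at least $d-22m(22m+1)>3n-6$.
\end{proof}

\subsection{No plane can be used for tying}

\begin{thm}\label{main}
For each $n\ge4$, there is an irreducible real zero polynomial $p$ in $n$ variables with the following properties.
\begin{enumerate}[(a)]
\item $C(p)$ is compact, and the gradient of $p$ vanishes at only finitely many of its boundary points.
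\item For each spectrahedron $S\supseteq C(p)$ and each two-dimensional affine subspace $\Pi\subseteq\R^n$ that meets the interior of $C(p)$, the set
\[\Pi\cap C(p)\cap\partial S\]
is finite. In particular, $S\cap\Pi\ne C(p)\cap\Pi$.
\end{enumerate}
\end{thm}

\begin{proof}
Take a datum as in Proposition \ref{general} and set $p(w):=P(e+w)$ for $w\in V_0\cong\R^n$. By Proposition \ref{cone}(c), $p$ is a real zero polynomial with $C(p)=\{w\mid e+w\in\overline\cO\}$. By Definition \ref{datum}(ii), each nonzero element $se+w$ of $\overline\cO$ has $s>0$. So $C(p)$ is compact, and $\overline\cO$ is the cone over $e+C(p)$. By Proposition \ref{cone}(a) and (b), we have $D_eP(e+w)\ne0$ for all but at most $m$ boundary points $w$. Euler's identity then gives $D_wp(w)\ne0$. This proves (a).

For a general three-dimensional subspace $W\ni e$, the numerator and the denominator of $\gamma$ stay coprime on $W$. Then $P|_W$ divides the irreducible form $Y$ from Proposition \ref{general}(b). Hence $P$ and $p$ are irreducible.

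\smallskip
Assume now that $\Pi\cap C(p)\cap\partial S$ is infinite for some $S$ and $\Pi$ as in (b). The origin is an interior point of $S$. So there is a pencil $L$ on $V$ such that $L(e)$ is the identity and $S=\{w\mid L(e+w)\succeq0\}$. Then $L\succeq0$ on $\overline\cO$.

The span $W$ of $e+\Pi$ is three-dimensional and meets $\cO\subseteq\cD$. Choose $j$ and $Y$ for it according to Proposition \ref{general}. The points $e+w$ with $w\in\Pi\cap C(p)\cap\partial S$ lie on the boundary of $\cO$, and $L$ is singular at each of them. After discarding at most $m$ of them, we are left with an infinite set $\mathcal A\subseteq\cD$ of pairwise nonproportional zeros of $\gamma$, and hence of $Y$. By B\'ezout's theorem, each form on $W$ that vanishes on $\mathcal A$ is divisible by $Y$.

\smallskip\noindent
\textbf{Claim.} There is a vector $\omega$ of forms on $W$ of equal degree, not all divisible by $Y$, such that
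\begin{equation}\label{normal}
L(u)\omega(u)=0\qquad\text{and}\qquad\omega(u)^TL(x)\omega(u)=\frac{\|\omega(u)\|^2}{D_e\gamma(u)}\,D_x\gamma(u)
\end{equation}
for all $x\in V$ and all $u\in W$ with $Y(u)=0$ and $N(u)\ne0$.

\smallskip\noindent
\textbf{Justification.} The form $\det L|_W$ vanishes on $\mathcal A$ and is therefore divisible by $Y$. So $L|_W$ has a nonzero kernel vector over the field of fractions of the graded domain $\R[W]/(Y)$. We clear denominators and take a nonzero homogeneous component. This gives a vector $\omega$ that satisfies the first equation.

Let $u\in\mathcal A$. The linear form $x\mapsto\omega(u)^TL(x)\omega(u)$ is nonnegative on $\cO$ and vanishes at $u$. Near $u$, the set $\cO$ is defined by $\gamma>0$, and $D_e\gamma(u)>0$. Hence the linear form is a multiple of $x\mapsto D_x\gamma(u)$. Evaluating at $x=e$ gives the second equation for $u\in\mathcal A$.

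For fixed $x$, multiply the difference of its two sides by $N(u)^2D_e\gamma(u)$. The result is a form in $u$ that vanishes on $\mathcal A$, so it is divisible by $Y$. Together with Proposition \ref{cone}(a), this proves the Claim.

\smallskip
By Proposition \ref{general}(a), Lemma \ref{branch} applies to the subspace $\pi_jW$ and the function $f_0:=\gamma_j\circ\pi_j^{-1}$. Note that $f_0-f=\gamma\circ\pi_j^{-1}$. Let $u(t)$ and $a(t)$ be the resulting arcs. For small $t>0$, the points $\pi_j^{-1}u(t)\in W$ satisfy $N\ne0$ and $\gamma=0$, and thus $Y=0$. They are pairwise nonproportional, while $\omega$ has only finitely many zeros on the projective curve $Y=0$. Hence
\[v(t):=\omega(\pi_j^{-1}u(t))\]
is a nonzero vector of convergent power series.

Set $L':=L\circ\pi_j^{-1}$. By Proposition \ref{cone}(d), Lemma \ref{limit} applies to $L'$ and $v(t)$. It yields a weighted Hankel pencil $G$ with $G\succeq0$ on $\Omega$. The first equation in \eqref{normal} says that $L'(g_ta(t))v(t)=0$. Therefore $G(a)\one=0$. The second equation says that the linear forms
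\[x\mapsto v(t)^TL'(g_tx)v(t)\qquad\text{and}\qquad x\mapsto D_{g_tx}(f_0-f)(u(t))\]
are proportional for small $t>0$. After rescaling, they converge to the nonzero linear forms $\lambda_G$ and $x\mapsto D_xh(a)$, by Lemmas \ref{limit}(b) and \ref{branch}(c). So $\lambda_G$ is a nonzero multiple of $x\mapsto D_xh(a)$. This contradicts Proposition \ref{bad}. Hence $\Pi\cap C(p)\cap\partial S$ is finite.

Finally, if $S\cap\Pi$ were equal to $C(p)\cap\Pi$, then the whole boundary curve of this compact planar set would lie in $\partial S$.
\end{proof}

\begin{rem}
We indicate in which respects Theorem \ref{main} cannot be improved. Let $C$ be any compact rigidly convex set.
\begin{enumerate}[(a)]
\item Given finitely many boundary points of $C$, we can intersect supporting half spaces at these points. The result is a polyhedron that contains $C$ and touches it in all of them. So there is no bound, independent of $S$, on the finite set in Theorem \ref{main}(b). For the same reason, tying is always possible along finitely many lines that meet the interior of $C$.
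\item Tying along a plane $\Pi$ that meets the interior of $C$ becomes possible if one admits projections of spectrahedra. Choose semialgebraically, for each point of $\Pi\cap\partial C$, a supporting half space $\{w\mid z^Tw\le1\}$ of $C$. The vectors $z$ form a semialgebraic set of dimension at most one. By Scheiderer's theorem \cite{sche}, the closed convex hull of such a set is the projection of a spectrahedron. The same is then true for its polar \cite{gn}, which contains $C$ and agrees with $C$ on $\Pi$.
\end{enumerate}
\end{rem}

\end{document}
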